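\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{{\cal K}}
\newcommand{\alt}{{\rm alt}}
\def\beginproof{\par\noindent {\bf Proof.}\ \ }
\def\endproof{\hskip .5cm $\Box$ \vskip .4cm}

\begin{document}

\title{Polynomial bound for the number of intersections of a trajectory with a semialgebraic set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.}\
A compact piece of a trajectory of a polynomial vector field has boundedly many isolated intersections with the algebraic hypersurfaces of degree $d$. Polynomial growth of this number in $d$ has been known under additional hypotheses on the vector field. We prove it for every polynomial vector field, real or complex. More generally, a trajectory of duration $T$ of an $L$-Lipschitz semialgebraic vector field on $\R^n$ enters and leaves a semialgebraic set at most $\beta^{c(n)}(1+LT)$ times, where $\beta$ bounds the number and the degrees of the defining polynomials. The proof covers the sets involved by Lipschitz graphs and measures tangency to a graph by a directional derivative. As applications, we bound the number of rational points on transcendental trajectories by a power of the logarithm of the height, and we bound the number of mode changes in second-order cone complementarity systems.

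\section{Introduction}

Many questions in dynamics, control and diophantine geometry reduce to counting how often a solution of a differential equation meets an algebraic set. Let $\xi$ be a polynomial vector field on $\C^n$ and let $\Gamma$ be a compact piece of one of its trajectories. Denote by $N(\Gamma,d)$ the largest number of isolated intersections of $\Gamma$ with an algebraic hypersurface of degree at most $d$. This number is finite, and the problem is whether a B\'ezout-type estimate holds:
\begin{equation}\label{question}
N(\Gamma,d)\le C\,d^{\,c}\qquad\mbox{with $C$ and $c$ independent of $d$.}
\end{equation}

The local version is well understood: the multiplicity of a single intersection grows polynomially in $d$, by the work of Nesterenko \cite{Nes} and Gabrielov \cite{Gab}. Global polynomial bounds hold for the triangular (Pfaffian) systems of Khovanskii \cite{Kho}. For general systems, Novikov and Yakovenko \cite{NY} gave the explicit bound $(2+R)^B$. Here $R$ bounds the coefficients and the size of the curve, and $B$ is a tower of exponentials in the degree and the dimension. The explicit bounds for Noetherian functions in \cite{Bin2} are not polynomial in the degree either.

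The closest earlier result is due to Binyamini \cite{Bin1}. He proved (\ref{question}) for vector fields with algebraic coefficients that satisfy his {\em constructible orbits} condition. He verified this condition for linear equations, for planar equations and for some equations related to the $j$-function. The later estimates in \cite{Bin3} are polynomial in the degree, but they also depend on arithmetic heights and on the distance to a locus of excess intersections. Polynomial bounds beyond the Pfaffian setting are one of the aims of the theory of sharp o-minimality \cite{BN}. To our knowledge, (\ref{question}) has remained open for a general polynomial vector field.

The same counting problem arises for nonsmooth systems, where the intersections are switching times. Sussmann \cite{Sus} bounded their number for piecewise analytic vector fields. Shen and Pang \cite{SP} and Shen \cite{Shen} treated linear complementarity systems and piecewise affine systems. These results use pieces that extend analytically across their boundaries. The projection onto a second-order cone has no such description at the vertex.

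Our approach has a parallel in the work of Chen, Ye, Zhang and Zhou \cite{CYZZ} on the complementarity set
$\Omega=\{(x,y)\,|\,\K\ni x\perp y\in\K\}$ of a second-order cone $\K$. They use the equation $\Pi_\K(x-y)=x$, where $\Pi_\K$ is the metric projection, to view this singular set as the graph of a Lipschitz map. Tangency to $\Omega$ then becomes an equation for a directional derivative:
\begin{equation}\label{source}
(d,w)\in T_\Omega(x,y)\quad\Longleftrightarrow\quad \Pi_\K'(x-y;d-w)=d.
\end{equation}
They extend this identity, known from earlier work, to second-order tangent sets.

We apply a similar device to arbitrary semialgebraic sets. Such a set, if it has empty interior, is covered by polynomially many Lipschitz graphs. For each graph, the residual of the equation corresponding to (\ref{source}) controls the motion of a trajectory relative to the graph. If the trajectory returns to the graph often, then either it lies in the graph for a while, or it often meets a new set of smaller dimension determined by the residual. Thus higher derivatives are replaced by at most $n$ applications of the first-order test. This yields the following results.
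\begin{enumerate}
\item[$\bullet$] A trajectory of duration $T$ of an $L$-Lipschitz semialgebraic vector field enters and leaves a semialgebraic set at most $\beta^{c(n)}(1+LT)$ times, where $\beta$ is the complexity of the data (Theorem \ref{main}).
\item[$\bullet$] The estimate (\ref{question}) holds for every polynomial vector field on $\C^n$, with an exponent depending only on $n$ (Theorem \ref{complex}). No hypothesis on the coefficients or on the invariant varieties is needed.
\item[$\bullet$] For a real vector field of degree $\delta$, the exponent $B$ of $R$ in the bound of \cite{NY} can be replaced by $\delta+1$, at the cost of a factor polynomial in the degrees (Corollary \ref{height}).
\item[$\bullet$] The number of rational points of height at most $H$ on a transcendental plane projection of $\Gamma$ is bounded by a power of $\log H$ (Corollary \ref{rational}). Strongly monotone second-order cone complementarity systems have uniformly boundedly many mode changes (Corollary \ref{soc}).
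\end{enumerate}

Section 2 collects the background. Section 3 studies Lipschitz graphs and their tangency residuals, and Section 4 proves the main bound. The applications are in Section 5.

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm, $|\cdot|_\infty$ for the maximum norm and ${\rm bd}\,S$ for the boundary of $S$. Lipschitz constants refer to Euclidean norms. The space $\R^0$ is a single point.

\begin{definition}
Let $\beta\ge2$. A semialgebraic set has complexity at most $\beta$ if it is a Boolean combination of sign conditions on at most $\beta$ real polynomials of degree at most $\beta$. The complexity of a map is that of its graph. A quantity is polynomially bounded if it is at most $\beta^{c}$, where $c$ depends only on the dimension $n$ under consideration.
\end{definition}

Nothing is assumed about the coefficients of the polynomials. We use quantifier elimination in the following form.

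\begin{lemma}\label{qe}{\rm \cite[Chapter 14]{BPR}}
Let a set be defined by a prenex first-order formula with at most $r$ variables, free or quantified. Suppose that its atoms are sign conditions on at most $\beta$ polynomials of degree at most $\beta$. Then the set has complexity at most $\beta^{c(r)}$.
\end{lemma}

In particular, polynomially bounded complexity is preserved when we take boundaries, preimages, compositions, infima or directional derivatives a number of times depending only on $n$. We also recall that the boundary of a semialgebraic set has empty interior, as does a finite union of such boundaries.

\begin{lemma}[Budan--Fourier]\label{bf}{\rm \cite[Chapter 2]{BPR}}
Let $p$ be a nonzero real polynomial in one variable. Let $V(t)$ be the number of sign changes in $p(t),p'(t),p''(t),\dots$, zeros being discarded. If $a<b$, then $p$ has at most $V(a)-V(b)$ roots in $(a,b]$.
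\end{lemma}

Two more classical facts will be needed. Markov's inequality states that a polynomial $p$ of degree at most $\Delta$ satisfies $\max_{[1,2]}|p'|\le2\Delta^2\max_{[1,2]}|p|$. McShane's formula
\begin{equation}\label{mcshane}
\widetilde\varphi(y)=\inf_{y'\in Y}\big\{\varphi(y')+\Lambda|y-y'|\big\}
\end{equation}
extends a $\Lambda$-Lipschitz function $\varphi$ from a nonempty set $Y$ to the whole space with the same Lipschitz constant.

\begin{lemma}\label{dd}
Let $\Psi:\R^l\to\R^k$ be semialgebraic and $\Lambda$-Lipschitz. Then
\[
\Psi'(z;e):=\lim_{t\downarrow0}\frac{\Psi(z+te)-\Psi(z)}{t}
\]
exists for all $z,e$, and it is $\Lambda$-Lipschitz in $e$. If $z(\cdot)$ is a $C^1$ curve, then $\Psi(z(\cdot))$ is locally Lipschitz and its derivative equals $\Psi'(z(t);\dot z(t))$ almost everywhere.
\end{lemma}

\beginproof
The difference quotient is a bounded semialgebraic function of $t$, so it has a limit. It is $\Lambda$-Lipschitz in $e$, and hence so is the limit. Finally,
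$\Psi(z(t+s))=\Psi(z(t)+s\dot z(t))+o(s)$, so the right derivative of $\Psi(z(\cdot))$ at $t$ is $\Psi'(z(t);\dot z(t))$.
\endproof

\begin{definition}
For a curve $x(\cdot)$, a set $S$ and an interval $J$, let $\alt(x,S,J)$ be the supremum of the numbers $N$ for which there are $t_0<\dots<t_N$ in $J$ such that, for each $i=1,\dots,N$, exactly one of $x(t_{i-1})$ and $x(t_i)$ belongs to $S$.
\end{definition}

The set $\{t\in J\,|\,x(t)\in S\}$ has at most $\alt(x,S,J)+1$ connected components. Moreover $\alt$ is subadditive when $J$ is cut into closed subintervals.

\section{Lipschitz graphs and their tangency residuals}

We first replace a semialgebraic set with empty interior by Lipschitz graphs. Decompositions of this type are known from the work of Mostowski \cite{Mos} and Kurdyka \cite{Kur}. We need polynomial bounds, so we give a direct proof.

\begin{proposition}\label{cover}
Let $1\le m\le n$, and let $E\subseteq\R^m$ have empty interior and complexity at most $\beta$. Then $E$ is covered by polynomially many sets, each of the form
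\[
\{y\,|\,y_1=\varphi(y_2,\dots,y_m)\}
\]
in some orthonormal coordinates. Here $\varphi:\R^{m-1}\to\R$ is semialgebraic and Lipschitz, and its complexity and Lipschitz constant are polynomially bounded.
\end{proposition}

\beginproof
We may assume that $E\ne\emptyset$. Let $P$ be the product of the nonzero polynomials describing $E$. Since $E$ has empty interior, $P$ vanishes on $E$. Its degree $\delta$ satisfies $1\le\delta\le\beta^2$. Write
\[
P(y+tv)=\sum_{i=0}^{\delta}P_i(y,v)\,t^i .
\]
The polynomial $P_\delta=P_\delta(v)$ is nonzero and does not depend on $y$. Let $V(y,v)$ be the number of sign changes in $P_0(y,v),\dots,P_\delta(y,v)$. Lemma \ref{bf}, applied to $t\mapsto P(y+tv)$, gives
\begin{equation}\label{drop}
P_\delta(v)\ne0,\quad t>0,\quad P(y+tv)=0\quad\Longrightarrow\quad V(y+tv,v)<V(y,v).
\end{equation}
Divide $[1,2]^m$ into closed cubes of side $h:=1/(4m\delta^4)$. For each such cube $Q$ and each $j\in\{0,\dots,\delta\}$, put
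\[
E_{Q,j}:=\{y\,|\,P(y)=0,\ \mbox{and } P_\delta(v)\ne0,\ V(y,v)=j\ \mbox{ for all } v\in Q\}.
\]
There are polynomially many of these sets. The condition $V(y,v)=j$ is a Boolean combination of sign conditions on $P_0,\dots,P_\delta$. Hence their complexity is polynomially bounded by Lemma \ref{qe}.

These sets cover $E$. Indeed, fix $y\in E$, and let $G(v)$ be the product of those $P_i(y,v)$ that do not vanish identically in $v$. Then $G\not\equiv0$ and $\deg G\le\delta^2$. Let $|G|$ attain its maximum over $[1,2]^m$ at $v_0$, and let $Q$ be a cube containing $v_0$. By Markov's inequality in each variable,
\[
|G(v)-G(v_0)|\le 2\delta^4mh\,|G(v_0)|=\tfrac12|G(v_0)|\qquad\mbox{for } v\in Q.
\]
So $G$ has no zero in $Q$. Each $P_i(y,\cdot)$ therefore has constant sign on $Q$, and $y\in E_{Q,j}$ for some $j$.

Now fix a nonempty $E_{Q,j}$. By (\ref{drop}), no difference of two of its points has the form $tv$ with $t>0$ and $v\in Q$. Choose orthonormal coordinates whose first axis $e$ points to the center of $Q$. This center has norm at most $2\sqrt m$, and $Q$ contains the ball of radius $h/2$ around it. Put $\Lambda:=4\sqrt m/h$. Then every vector $e+\eta$ with $|\eta|\le1/\Lambda$ is a positive multiple of a point of $Q$. It follows that
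\[
|y_1-y_1'|\le\Lambda\,|(y_2,\dots,y_m)-(y_2',\dots,y_m')|\qquad\mbox{for all } y,y'\in E_{Q,j}.
\]
Thus $E_{Q,j}$ is the graph of a $\Lambda$-Lipschitz function on a subset of $\R^{m-1}$. Extend this function by (\ref{mcshane}) and apply Lemma \ref{qe}.
\endproof

We shall apply Proposition \ref{cover} repeatedly, each time in one variable fewer. The next definition records the outcome.

\begin{definition}
Let $0\le k\le n$. A flag of length $k$ consists of orthonormal coordinates on $\R^n$ and hypersurfaces
\[
\Sigma_j=\{x\,|\,x_j=\varphi_j(x_{j+1},\dots,x_n)\},\qquad j=1,\dots,k,
\]
where each $\varphi_j:\R^{n-j}\to\R$ is semialgebraic and Lipschitz.
\end{definition}

Fix a flag of length $k\ge1$ and write $x=(u,z)\in\R^k\times\R^{n-k}$. Let $\Lambda\ge1$ be a common Lipschitz constant of the $\varphi_j$, and set
\[
M:=8\Lambda+1,\qquad \lambda:=2\sqrt n\,M^{2n}.
\]
Solving the equations of $\Sigma_k,\Sigma_{k-1},\dots,\Sigma_1$ in this order, we find
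\[
\Sigma:=\Sigma_1\cap\dots\cap\Sigma_k=\{(\Psi(z),z)\,|\,z\in\R^{n-k}\}
\]
for a semialgebraic map $\Psi$. The map $z\mapsto(\Psi(z),z)$ is a composition of $k$ maps that are $(1+\Lambda)$-Lipschitz, so it is $M^k$-Lipschitz.

Let $F=(F_1,\dots,F_k,F^z):\R^n\to\R^k\times\R^{n-k}$ be a semialgebraic $L$-Lipschitz vector field, with $L>0$. Its {\em tangency residual} $\rho:\R^{n-k}\to\R^k$ is defined by
\begin{equation}\label{residual}
\rho_j(z):=M^j\Big[F_j(\Psi(z),z)-\Psi_j'\big(z;F^z(\Psi(z),z)\big)\Big],\qquad j=1,\dots,k.
\end{equation}
As in (\ref{source}), $\rho(z)=0$ exactly when $F$ is tangent to $\Sigma$ at $(\Psi(z),z)$. The $2k$ semialgebraic sets
\[
Z_{j,\sigma}:=\{z\,|\,\sigma\rho_j(z)=|\rho(z)|_\infty\},\qquad j=1,\dots,k,\quad\sigma=\pm1,
\]
cover $\R^{n-k}$. We call
\begin{equation}\label{exceptional}
E:=\bigcup_{j,\sigma}{\rm bd}\,Z_{j,\sigma}
\end{equation}
the {\em exceptional set} of the flag. It has empty interior, and it is empty if $k=n$.

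The following estimate is related to the disconjugacy argument of de la Vall\'ee Poussin \cite{VP} and to the switching estimates in \cite{Sus}. It does not require $\rho$ to be continuous.

\begin{proposition}\label{three}
Let $x(t)=(u(t),z(t))$ solve $\dot x=F(x)$ on an interval $J$ of length at most $1/(4\lambda L)$. Let $J_1,J_2,J_3\subseteq J$ be closed intervals with disjoint interiors, listed from left to right. Suppose that $x(\cdot)$ meets each of $\Sigma_1,\dots,\Sigma_k$ during each of them. Then either $z(t)\in E$ for some $t\in J$, or $x(t)\in\Sigma$ for all $t\in J_2$.
\end{proposition}

\beginproof
Put $w_j(t):=M^j\big[x_j(t)-\Psi_j(z(t))\big]$ for $j=1,\dots,k$. By Lemma \ref{dd}, $w$ is absolutely continuous and
\[
\dot w_j=M^j\big[F_j(x)-\Psi_j'(z;F^z(x))\big]\quad\mbox{a.e.}
\]
In this formula and in (\ref{residual}), $\Psi_j'$ is evaluated at the same base point $z$, and only the directions differ. Since $\Psi_j'(z;\cdot)$ is $M^k$-Lipschitz and $|x-(\Psi(z),z)|\le\sqrt k\,|w|_\infty$, we obtain
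\begin{equation}\label{ode}
|\dot w-\rho(z)|_\infty\le M^k(1+M^k)L\sqrt k\,|w|_\infty\le\lambda L\,|w|_\infty\quad\mbox{a.e.}
\end{equation}

Next, suppose that $x(t)\in\Sigma_j$. We have $\Psi_j(z)=\varphi_j(\Psi_{j+1}(z),\dots,\Psi_k(z),z)$. Hence at the time $t$,
\[
|x_j-\Psi_j(z)|\le\Lambda\sum_{j<i\le k}|x_i-\Psi_i(z)|.
\]
Multiplying by $M^j$ gives
\begin{equation}\label{small}
x(t)\in\Sigma_j\quad\Longrightarrow\quad |w_j(t)|\le\frac{\Lambda}{M-1}\,|w(t)|_\infty=\frac18\,|w(t)|_\infty .
\end{equation}

Assume now that $z(t)\notin E$ for all $t\in J$. By connectedness, $z(J)$ lies in a single set $Z_{j,\sigma}$. For this index $j$, choose $t_1\in J_1$ and $t_3\in J_3$ with $x(t_1),x(t_3)\in\Sigma_j$. Let
\[
\mu:=\max_{t\in[t_1,t_3]}|w(t)|_\infty .
\]
By (\ref{ode}), (\ref{small}) and the bound on the length of $J$,
\begin{equation}\label{integral}
\int_{t_1}^{t_3}|\rho(z(t))|_\infty\,dt=\sigma\int_{t_1}^{t_3}\rho_j(z(t))\,dt
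\le|w_j(t_1)|+|w_j(t_3)|+\frac\mu4\le\frac\mu2 .
\end{equation}
For each $i\le k$ there is $s_i\in J_2\subseteq[t_1,t_3]$ with $x(s_i)\in\Sigma_i$. Then $|w_i(s_i)|\le\mu/8$ by (\ref{small}). Integrating (\ref{ode}) from $s_i$ and using (\ref{integral}), we get
\[
|w_i(t)|\le\frac\mu8+\frac\mu2+\frac\mu4=\frac{7\mu}8\qquad\mbox{for all } t\in[t_1,t_3].
\]
This holds for every $i$, so $\mu\le7\mu/8$. Hence $\mu=0$, and $x(t)\in\Sigma$ on $J_2$.
\endproof

\section{Intersection bound for Lipschitz semialgebraic vector fields}

We now combine the two propositions. Each application of Proposition \ref{three} either lengthens a flag or reduces the problem to a lower dimension.

\begin{theorem}\label{main}
For every $n$ there is a constant $c(n)$ with the following property. Let $U\subseteq\R^n$, let $F:U\to\R^n$ be an $L$-Lipschitz semialgebraic map, and let $S\subseteq\R^n$ be semialgebraic. Suppose that $F$ and $S$ have complexity at most $\beta$. Then every solution $x:[0,T]\to U$ of $\dot x=F(x)$ satisfies
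\[
\alt(x,S,[0,T])\le\beta^{c(n)}(1+LT).
\]
\end{theorem}

\beginproof
We use induction on $n$. The case $n=0$ is trivial, so let $n\ge1$. Extend each component of $F$ by (\ref{mcshane}). This multiplies $L$ by at most $\sqrt n$ and keeps the complexity polynomially bounded, so we may assume that $U=\R^n$. We may also assume that $L>0$, since the case $L=0$ follows by letting $L\downarrow0$.

\medskip\noindent
Step 1. {\em A tree of flags.} The root is the flag of length $0$. For it we put $z=x$ and define the exceptional set to be ${\rm bd}\,S$.

Suppose that a flag of length $k<n$ has been constructed, with exceptional set $E\subseteq\R^{n-k}$. Cover $E$ by graphs as in Proposition \ref{cover}. Each graph has the form $x_{k+1}=\varphi_{k+1}(x_{k+2},\dots,x_n)$ after an orthogonal change of the coordinates $z$. Such a change preserves the form of $\Sigma_1,\dots,\Sigma_k$, as well as the complexity and Lipschitz constants of $\varphi_1,\dots,\varphi_k$. So each graph defines a flag of length $k+1$, which we call a child. By construction,
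\begin{equation}\label{child}
z\in E\quad\Longrightarrow\quad (u,z)\in\Sigma_{k+1}\ \mbox{ for some child and all } u\in\R^k.
\end{equation}
For a flag of length $k\ge1$, we also consider the reduced vector field and the reduced set
\[
\bar F(z):=F^z(\Psi(z),z),\qquad \bar S:=\{z\,|\,(\Psi(z),z)\in S\}.
\]

The tree depends only on $F$ and $S$, and its depth is at most $n$. By Lemma \ref{qe} and Proposition \ref{cover}, the complexities and the Lipschitz constants of the $\varphi_j$ at one level are bounded by a power of the corresponding bounds at the previous level. Consequently there is a polynomially bounded integer $b\ge2$ such that
\begin{enumerate}
\item[(a)] every flag in the tree has at most $b$ children;
\item[(b)] for every flag of positive length, $\lambda\le b$, the field $\bar F$ is $bL$-Lipschitz, and $\bar F$ and $\bar S$ have complexity at most $b$.
\end{enumerate}

\medskip\noindent
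Step 2. {\em Motion inside a graph.} Fix a closed interval $I\subseteq[0,T]$ of length at most $1/(4bL)$. Consider a flag of length $k\ge1$, and suppose that $x(t)\in\Sigma$ on a closed interval $J\subseteq I$. On $J$ we then have $\dot z=\bar F(z)$, and $x(t)\in S$ if and only if $z(t)\in\bar S$. The induction hypothesis in dimension $n-k$ and (b) give
\[
\alt(x,S,J)\le2\,b^{\,c(n-k)}.
\]
Hence there is a polynomially bounded integer $\kappa\ge1$ such that, for every flag of positive length in the tree and every closed interval $J\subseteq I$,
\begin{equation}\label{inside}
x(J)\subseteq\Sigma\quad\Longrightarrow\quad\alt(x,S,J)<\kappa.
\end{equation}

\medskip\noindent
Step 3. {\em Passing to a child.} Call a closed interval $J\subseteq I$ {\em adapted} to a flag of length $k$ if $\alt(x,S,J)\ge\kappa$ and $x(\cdot)$ meets each of $\Sigma_1,\dots,\Sigma_k$ during $J$. Any larger closed subinterval of $I$ is then adapted as well.

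Let $N\ge1$, and suppose that $3bN$ intervals with disjoint interiors are adapted to a flag of length $k$. We claim that $k<n$, and that $N$ intervals with disjoint interiors are adapted to one of its children.

Order the intervals from left to right and group them into $bN$ consecutive triples. The convex hulls of the triples have disjoint interiors and are adapted to the flag. We check that $z(\cdot)$ meets the exceptional set during each hull.
\begin{enumerate}
\item[$\bullet$] If $k=0$, this holds because $x(\cdot)$ takes values both in $S$ and outside $S$ there.
\item[$\bullet$] If $k\ge1$, apply Proposition \ref{three} with $J$ equal to the hull. Its second alternative is excluded by (\ref{inside}), because the middle interval is adapted.
\end{enumerate}
In particular the exceptional set is nonempty, so $k<n$. By (\ref{child}), each hull is adapted to some child. By (a), at least $N$ hulls are adapted to the same child. This proves the claim.

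\medskip\noindent
Step 4. {\em Conclusion.} Suppose that $\alt(x,S,I)\ge(3b)^{n+1}\kappa$. Cutting an alternating sequence at every $\kappa$-th point gives $(3b)^{n+1}$ intervals with disjoint interiors, all adapted to the root. Applying Step 3 $n$ times, we obtain $3b$ such intervals adapted to a flag of length $n$. This contradicts Step 3. Therefore
\[
\alt(x,S,I)<(3b)^{n+1}\kappa.
\]
Finally, $[0,T]$ can be cut into at most $1+4bLT$ intervals of length at most $1/(4bL)$. By subadditivity,
\[
\alt(x,S,[0,T])\le(3b)^{n+1}\kappa\,(1+4bLT).
\]
Since $b$ and $\kappa$ are polynomially bounded, the theorem follows.
\endproof

\begin{remark}
Descent through varieties of decreasing dimension is familiar from multiplicity estimates such as \cite{Nes}. In the proof above, the Lipschitz constants of the graphs are controlled by degrees alone. Moreover, Proposition \ref{three} compares the residual only with the distance from the graph, and uses no lower bound for either. This is why a trajectory that passes extremely close to an invariant variety causes no loss.
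\end{remark}

\section{Zeros, rational points and mode changes}

In this section $c$ denotes an exponent that depends only on $n$ and may change from line to line. We begin with the estimate (\ref{question}). The passage from real to complex zeros by the argument principle is standard.

\begin{theorem}\label{complex}
Let $\xi$ be a polynomial vector field on $\C^n$ and $P$ a polynomial, both of degree at most $d$, where $d\ge2$. Let $x(\cdot)$ be a holomorphic solution of $\dot x=\xi(x)$ on the disc $|t|<r$, with values in a closed ball $B$ on which $\xi$ is $L$-Lipschitz. If $P(x(t))\not\equiv0$, then $P(x(t))$ has at most
\[
d^{\,c}(1+Lr)
\]
zeros in the disc, counted with multiplicity. In particular, for every polynomial vector field and every compact piece $\Gamma$ of a trajectory, there is $C=C(\xi,\Gamma)$ such that $N(\Gamma,d)\le Cd^{\,c}$ for all $d\ge1$.
\end{theorem}

\beginproof
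Take $0<s<r$ such that $P(x(t))$ has no zero on $|t|=s$, and let $N$ be the number of its zeros in $|t|<s$. Fix $A>s\max_B|\xi|$, and put
\[
X(\theta):=x(se^{i\theta}),\qquad\omega(\theta):=Ae^{i\theta},\qquad\theta\in[0,2\pi].
\]
Then
\[
\frac{dX}{d\theta}=\frac{is}{A}\,\omega\,\xi(X),\qquad\frac{d\omega}{d\theta}=i\omega .
\]
The right-hand side is a real polynomial vector field on $U:=B\times\{|\omega|\le A\}\subseteq\R^{2n+2}$, and it is $(sL+2)$-Lipschitz there. This field and the set $S:=\{(X,\omega)\,|\,{\rm Re}\,P(X)>0\}$ have complexity at most $d+2n+4$.

By the argument principle, a continuous argument of $P(X(\theta))$ increases by $2\pi N$ on $[0,2\pi]$. It therefore passes in order through at least $2N$ consecutive multiples of $\pi$ when $N\ge1$. So $\alt((X,\omega),S,[0,2\pi])\ge N$. Theorem \ref{main} gives $N\le d^{\,c}(1+Lr)$. Letting $s\uparrow r$ proves the first assertion.

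For the second, cover $\Gamma$ by the images of finitely many discs on which the solution is holomorphic and bounded. The number of discs and the corresponding constants $L$ and $r$ do not depend on $P$.
\endproof

The real case also gives the dependence on the size of the data studied in \cite{NY}.

\begin{corollary}\label{height}
Let $R\ge1$ and $d,\delta\ge1$. Let $\xi$ be a polynomial vector field on $\R^n$ of degree at most $\delta$, with coefficients bounded by $R$ in absolute value. A trajectory of duration at most $2R$ that stays in $[-R,R]^n$ has at most
\[
(d+\delta)^{c}R^{\delta+1}
\]
isolated intersection times with any algebraic hypersurface of degree at most $d$.
\end{corollary}

\beginproof
On the cube, each partial derivative of each component of $\xi$ is bounded by $\delta(\delta+1)^nR^\delta$. Apply Theorem \ref{main} with $U$ equal to the cube and $S$ equal to the hypersurface. Each isolated intersection time is a component of $\{t\,|\,x(t)\in S\}$.
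\endproof

We turn to rational points. The height of a reduced fraction $p/q$ is $\max\{|p|,|q|\}$. Bounds that are polynomial in the logarithm of the height are of the type conjectured by Wilkie, and they were proved for Pfaffian structures in \cite{BNZ}. For trajectories, the next statement was obtained in \cite{Bin1} under the hypotheses recalled in the introduction. The deduction from a zero estimate follows Bombieri and Pila \cite{BP} and Masser \cite{Mas}.

\begin{corollary}\label{rational}
Let $x(\cdot)$ be a holomorphic solution of a polynomial differential equation $\dot x=\xi(x)$ in $\C^n$, defined on a connected open set $W\subseteq\C$. Let $W_0\subseteq W$ be compact. Let $f$ and $g$ be polynomials in the coordinates of $x(t)$ that are algebraically independent as functions of $t$. Then there is $C$ such that, for all $H\ge3$, at most $C(\log H)^{c}$ points $t\in W_0$ have both $f(t)$ and $g(t)$ rational of height at most $H$.
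\end{corollary}

\beginproof
By compactness, it suffices to count such points in a disc $|t-t_0|\le s$ for which the closed disc of radius $2s$ lies in $W$. Let $A\ge1$ bound $|f|$ and $|g|$ on the larger disc. For an integer $d\ge1$, list the $q:=(d+1)^2$ functions $f^ig^j$ with $0\le i,j\le d$ as $\psi_1,\dots,\psi_q$. Given points $t_1,\dots,t_q$ that are to be counted, put
\[
\Delta(\zeta):=\det\Big(\psi_k\big(t_0+\zeta(t_l-t_0)\big)\Big)_{k,l=1}^q,\qquad|\zeta|\le2.
\]
Expanding the $\psi_k$ in Taylor series at $t_0$ shows that $\Delta$ vanishes at $0$ to order at least $q(q-1)/2$. The maximum principle therefore gives
\[
|\Delta(1)|\le2^{-q(q-1)/2}\,q^qA^{2dq}.
\]
On the other hand, clearing denominators shows that either $\Delta(1)=0$ or $|\Delta(1)|\ge H^{-2dq}$.

Take $d=\lceil C_1\log H\rceil$, with $C_1$ so large in terms of $A$ that $2^{(q-1)/2}>q(AH)^{2d}$ for all $H\ge3$. Then $\Delta(1)=0$ for every choice of the points. So a nontrivial linear combination of $\psi_1,\dots,\psi_q$ vanishes at all the points to be counted. This combination is a polynomial in $x(t)$ of degree $O(\log H)$. By algebraic independence it does not vanish identically, and Theorem \ref{complex} applies.
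\endproof

Theorem \ref{main} also covers the nonsmooth cones considered in \cite{CYZZ}. Let $\K\subseteq\R^m$ be a product of second-order cones $\K_i$, and consider the system
\begin{equation}\label{lcs}
\dot x=Ax+Bu,\qquad y=Cx+Du,\qquad\K\ni u\perp y\in\K,
\end{equation}
with state $x\in\R^n$. Its {\em mode} records, for each $i$, whether each of $u_i$ and $y_i$ is zero, a nonzero boundary point of $\K_i$, or an interior point of $\K_i$.

\begin{corollary}\label{soc}
Suppose that $v^TDv\ge\sigma|v|^2$ for all $v$, with $\sigma>0$. Put $L:=\|A\|+\|B\|\,\|C\|/\sigma$. For every solution of (\ref{lcs}), the interval $[0,T]$ splits into at most $N(n,m)(1+LT)$ intervals, possibly single points, on each of which the mode is constant. The number $N(n,m)$ depends only on $n$ and $m$.
\end{corollary}

\beginproof
The complementarity problem for $u$ is strongly monotone. Hence it has a unique solution $u(x)$, which is Lipschitz in $x$ with constant $\|C\|/\sigma$; see \cite[Section 2.3]{FP}. This solution is characterized by $\Pi_\K(u-Cx-Du)=u$. By Lemma \ref{qe}, the $L$-Lipschitz field $Ax+Bu(x)$ has complexity bounded in terms of $n$ and $m$. The same is true of the set of states in any given mode. Apply Theorem \ref{main} to each of these sets, of which there are at most $6^m$.
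\endproof

The following example shows which features of the bounds are necessary.

\begin{example}{\rm
Let $\Theta$ denote the rotation of the plane by a right angle.

(i) For $\dot x=L\Theta x$, a nonzero trajectory crosses the line $x_1=0$ about $LT/\pi$ times. So the linear dependence on $LT$ is optimal. For odd $\delta$, the field $2^{-\delta}R\,|x|^{\delta-1}\Theta x$ on the circle $|x|=R$ shows in the same way that the exponent $\delta+1$ in Corollary \ref{height} is optimal.

(ii) Let $x(t)=(e^{a_1t},\dots,e^{a_nt})$, with real $a_1,\dots,a_n$ linearly independent over $\mathbb Q$. No nonzero polynomial vanishes identically on this trajectory. Yet some nonzero polynomial of degree at most $d$ vanishes at any $\binom{d+n}{n}-1$ prescribed times. So the exponent in (\ref{question}) cannot be smaller than $n$ in general.

(iii) The field $F(x)=|x|^{-1/2}(-x+\Theta x)$, with $F(0)=0$, is semialgebraic and H\"older continuous. In polar coordinates, $\dot r=-r^{1/2}$ and $\dot\theta=r^{-1/2}$. Every nonzero trajectory reaches the origin in finite time, and $\theta+\log r$ is constant along it. It therefore crosses the line $x_1=0$ infinitely often. So Lipschitz continuity cannot be weakened to H\"older continuity.
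}\end{example}

\begin{remark}
The exponent $c(n)$ given by the proof is computable but large, and we have not determined its optimal value. The proof uses the ordering of the time axis. It does not give B\'ezout bounds for systems of equations on leaves of dimension two or more, which would be needed for the sharp o-minimality of structures generated by Noetherian functions.
\end{remark}

\end{document}
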